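\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Chi{\mathcal X}
\def\RR{{\mathbb R}}
\def\Vol{\mbox{\rm Vol}}
\def\Per{\mbox{\rm Per}}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}
\def\sd{\bigtriangleup}

\begin{document}

\title[Stability of the Coulomb energy in all dimensions]
{Stability of the Coulomb energy, \\ with optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Riesz energy of a set in $\RR^n$, with kernel $|x|^{-\lambda}$, falls short of its maximum by a fraction of at least $c\lambda(n-\lambda)n^{-2}$ times the squared asymmetry of the set, where $c$ is an absolute constant. This order is optimal for all $n\ge2$ and $0<\lambda<n$. The proof also gives the quantitative isoperimetric inequality with the optimal order $1/n$, and Guo's conjecture for characteristic functions.
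\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main result}

For $0<\lambda<n$, the {\em Riesz energy} of a set $A\subset\RR^n$ of finite positive volume is
$$
\E(A)=\int_A\int_A |x-y|^{-\lambda}\,dxdy\,.
$$
When $\lambda=n-2$, this is the {\em Coulomb energy} of a uniform charge on $A$. By the Riesz-Sobolev inequality, it cannot exceed the energy of the centered ball $A^*$ of the same volume. Stability means that the {\em deficit} controls the {\em Fraenkel asymmetry}, where these are defined by
$$
\delta(A)=\frac{\E(A^*)-\E(A)}{|\E(A^*)|}\,,\qquad
\alpha(A)=\inf_\tau\frac{\Vol\bigl((\tau A)\sd A^*\bigr)}{2\Vol(A)}\,,
$$
with $\tau$ ranging over translations. Burchard and Chambers~\cite{BC} proved that $\delta\ge c\,\alpha^2$ for the Coulomb energy in $\RR^3$. The same bound, with a constant depending on $n$ and $\lambda$, is now known for all Riesz energies. How large is the best constant? We determine it up to an absolute factor.

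\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for all $n\ge2$, all $\lambda\in(0,n)$, and all $A\subset\RR^n$ of finite positive volume,
\begin{equation}\label{eq:main}
\delta(A)\ge c\,\frac{\lambda(n-\lambda)}{n^2}\,\alpha(A)^2\,.
\end{equation}
For every such $n$ and $\lambda$, the inequality is false with $c>162$.
\end{theorem}

In particular, the best constant for the Coulomb energy is of order $1/n$. The proof uses no compactness, and $c$ could be computed from it. The value would be very small, and we do not find the exact best constant for any $n$ and $\lambda$.

The exponent $2$ was obtained for $\lambda<n-1$ by Fusco and Pratelli~\cite{FP} and by Burchard and Chambers~\cite{BC2}. Frank and Lieb~\cite{FL} obtained it for all $\lambda<n$ from Christ's stability theorem for the Riesz-Sobolev inequality~\cite{Christ}. These papers do not track the constant. Yan and Yao~\cite{YY} gave an elementary proof that covers general densities and is uniform in $\lambda$ for fixed $n$. It rests on a comparison with the quadratic kernel, which loses a factor exponential in $\lambda$. For the isoperimetric inequality, the exponent $2$ is due to Fusco, Maggi, and Pratelli~\cite{FMP}, and Figalli, Maggi, and Pratelli~\cite{FiMP} found a constant of order $n^{-17}$. For fractional perimeters, see~\cite{FFMMM}.

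Constants of the optimal order in $n$ are known for some functional inequalities. The first such result, for the Sobolev inequality, is due to Dolbeault, Esteban, Figalli, Frank, and Loss~\cite{DEFFL}; see~\cite{CLT,ZZ} for extensions. We take two ideas from~\cite{DEFFL}. One is to use a spectral gap only on the bounded part of a perturbation, and to apply the inequality itself to the large part. The other, which goes back to~\cite{Christ}, is to pass from a local to a global bound along a continuous path of rearrangements.

The proof of Theorem~\ref{thm:main} has three parts. We first treat sets that differ from the ball only in a shell of width comparable to $1/n$. As in Fuglede's work~\cite{Fu} and in~\cite{BC2}, we expand in spherical harmonics. The singularity of the kernel is handled by chaining along great circles, which requires no regularity of the set. We then control the mass outside the shell, by positive definiteness when $\lambda/n$ stays away from $1$, and by radial changes of variables otherwise. Finally, polarization reduces the problem to sets of small asymmetry.

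%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation, and a stronger inequality}

Throughout, $n\ge2$, and $c,C$ denote positive absolute constants that may change from line to line. We write $B$ for the unit ball, $\omega_n$ for its volume, and $R_A$ for the radius of $A^*$.

For $n<\lambda<n+1$, let $\E$ be minus the fractional perimeter,
$$
\E(A)=-\int_A\int_{\RR^n\setminus A}|x-y|^{-\lambda}\,dxdy\,.
$$
Then $\E(A)\le\E(A^*)$ still holds~\cite{AL}, and we define $\delta(A)$ as before. We measure asymmetry by
$$
\beta(A)=\inf_\tau\frac1{\Vol(A)}\int_{(\tau A)\sd A^*}
\min\Bigl\{1,\Bigl|\frac{|x|^n}{R_A^n}-1\Bigr|\Bigr\}\,dx\,.
$$
Replacing $\tau A\setminus A^*$ and $A^*\setminus\tau A$ by annuli adjacent to $\partial A^*$ shows that $\alpha^2\le\beta\le2$. Hence the next result contains Eq.~\eqref{eq:main}.

\begin{theorem}\label{thm:strong}
For all $\lambda\in(0,n)\cup(n,n+1)$ and all $A\subset\RR^n$ of finite positive volume,
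$$
\delta(A)\ge c\,\frac{\lambda|n-\lambda|}{n^2}\,\beta(A)\,.
$$
The order of the constant is optimal, even with $\alpha^2$ in place of $\beta$.
\end{theorem}

\begin{corollary}\label{cor:iso}
Every $A\subset\RR^n$ of finite perimeter and finite positive volume satisfies
$$
\frac{\Per(A)-\Per(A^*)}{\Per(A^*)}\ge\frac cn\,\beta(A)\ge\frac cn\,\alpha(A)^2\,.
$$
The order $1/n$ is optimal.
\end{corollary}

For $\lambda<n$, the energy extends to a positive definite quadratic form $\E(f)$ on $L^1\cap L^\infty$. Guo conjectured that, for the Coulomb kernel, $\E(f^*)-\E(f)$ controls $\inf_\tau\E(f\circ\tau-f^*)$; see~\cite[Eq.~(3)]{BC}. Yan and Yao~\cite{YY} disproved this for general densities, and proved it with a constant that depends on the norms of $f$ and the diameter of its support. For characteristic functions no such dependence is needed.

\begin{corollary}\label{cor:Guo}
If $0<\lambda<n-1$, then every $A\subset\RR^n$ of finite positive volume satisfies
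$$
\E(A^*)-\E(A)\ge c\,\frac{\lambda(n-1-\lambda)}{n^2}\,\inf_\tau\E(\Chi_{\tau A}-\Chi_{A^*})\,.
$$
For the Coulomb energy, the resulting order $1/n$ is optimal. For $n-1\le\lambda<n$, no such inequality holds with a positive constant.
\end{corollary}

We now fix coordinates. Set
$$
p=\frac{2n}{2n-\lambda}\in(1,4)\,,\qquad\text{so that}\quad
p-1=\frac{p\lambda}{2n}\,,\quad 2-p=\frac{p(n-\lambda)}n\,.
$$
Write $x=r\theta$ with $|\theta|=1$ and $r^n=\xi^p$. Let $\sigma$ be the uniform {\em probability} measure on the unit sphere, and let $v=\Vol/\omega_n$. Then $dv=p\xi^{p-1}d\xi d\sigma$, and the ball $U_a=\{\xi<a\}$ has $v(U_a)=a^p$. For two points $x,x'$, put $t=\theta\cdot\theta'$ and $d=|\theta-\theta'|$. We have
\begin{equation}\label{eq:k}
\frac{dxdx'}{|x-x'|^\lambda}=(p\omega_n)^2\,k\,d\xi d\sigma\,d\xi'd\sigma'\,,
\qquad k=\Bigl(\frac r{r'}+\frac{r'}r-2t\Bigr)^{-\lambda/2}\,.
\end{equation}
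Note that $k\le d^{-\lambda}$, and that $k$ is a decreasing function of $|\log(\xi/\xi')|$.

Let $b=\int(1-t)d^{-\lambda}\,d\sigma(\theta')$, and let $\langle\cdot\rangle$ denote the mean with respect to the probability measure $b^{-1}(1-t)d^{-\lambda}d\sigma(\theta')$. Under this measure, $(1-t)/2$ has the Beta distribution with parameters $\frac{n+1-\lambda}2$ and $\frac{n-1}2$. Therefore
\begin{equation}\label{eq:moments}
\begin{aligned}
\langle1+t\rangle&=\frac{p(n-1)}n\,,\qquad
\langle t(1+t)\rangle=\frac{2(n-1)(p-1)}{2n-\lambda+2}\ge\frac{p-1}3\,,\\
\Bigl\langle\frac t{1-t}\Bigr\rangle&=\frac\lambda{2(n-1-\lambda)}\quad\text{if }\lambda<n-1\,.
\end{aligned}
\end{equation}

The potential of the unit ball is $\Phi(x)=\int_B|x-y|^{-\lambda}dy$ for $\lambda<n$. For $\lambda>n$ and $x\in B$ we set $\Phi(x)=-\int_{\RR^n\setminus B}|x-y|^{-\lambda}dy$. In both cases $\E(B)=\int_B\Phi$, and the divergence theorem gives
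$$
\Phi(x)=\frac1{n-\lambda}\int_{\partial B}\frac{(y-x)\cdot y}{|x-y|^\lambda}\,dS(y)\,,\qquad x\in B\,.
$$
The integrand is homogeneous of degree $1-\lambda$ in $x-y$. A second use of the divergence theorem, in $x$, yields
\begin{equation}\label{eq:ball}
\E(B)=\frac{(n\omega_n)^2\,b\,\langle1-t\rangle}{(n-\lambda)(n+1-\lambda)}=\frac{(p\omega_n)^2b}{2-p}\,.
\end{equation}
We regard $\phi=\omega_n\Phi/\E(B)$ as a function of $\xi$. Its mean over $B$ is $1$. If $\lambda<n$, then $\phi$ is continuous and decreasing, and $\phi(1)=1/p$.

It is convenient to normalize the deficit as
\begin{equation}\label{eq:D}
D(A)=\frac{\E(A^*)-\E(A)}{(p\omega_n)^2b}=\frac{v(A)^{2/p}}{2-p}-\frac{\E(A)}{(p\omega_n)^2b}\ge0\,.
\end{equation}
If $v(A)=1$, then $\delta(A)=|2-p|D(A)$, and the inequality in Theorem~\ref{thm:strong} is equivalent to $D(A)\ge c(p-1)\beta(A)$.

For $\lambda<n$, we also write $\|f\|_\E^2=\E(f)/\E(B)$ and $V(G)=2\int_G|\phi-1/p|\,dv$. The inner product of $\Chi_G$ with $\Chi_B$ is
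\begin{equation}\label{eq:inner}
\int_G\phi\,dv=1+\frac{v(G)-1}p-\frac12V(G\sd B)\,.
\end{equation}
In particular,
\begin{equation}\label{eq:V}
\delta(A)=V(A\sd B)-\|\Chi_A-\Chi_B\|_\E^2\qquad\text{if }v(A)=1\,.
\end{equation}

Finally, define
$$
L(\xi)=\int_1^\xi s^{1-p}\,ds\,,\qquad w(\xi)=\frac{2(\xi-\xi^{p-1})}{2-p}\,,\qquad
j(v)=\frac{v^{2/p}-2v/p}{2-p}\,.
$$
Then $w=2\xi^{p-1}L(\xi)$ and $j=v\bigl(L(v^{1/p})-\frac1p\bigr)$. Both functions are convex, with
\begin{equation}\label{eq:wj}
\begin{gathered}
w(1)=0\,,\qquad w'(1)=2\,,\qquad w''=2(p-1)\xi^{p-3}\,,\\
j'(1)=0\,,\qquad j''=2p^{-2}v^{-2(p-1)/p}\,.
\end{gathered}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary estimates}

All sets in this section are bounded. The quantity
$$
X(A)=\frac2b\iint_{\xi'<\xi}\Chi_A(x)\bigl(1-\Chi_A(x')\bigr)\,k\,d\xi d\sigma\,d\xi'd\sigma'
$$
vanishes on centered balls. It is a non-local relative of the oscillation index of Fusco and Julin~\cite{FJ}. The first lemma comes from ordering pairs of points by their distance to the origin, as in~\cite[Lemma~3]{BC}.

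\begin{lemma}\label{lem:identity}
$\displaystyle D(A)=X(A)-\int_Aw\,d\xi d\sigma+j(v(A))$.
\end{lemma}

\begin{proof}
Write $\Chi,\Chi'$ for $\Chi_A(x),\Chi_A(x')$. Then $(p\omega_n)^{-2}\E(A)$ is the integral against $k$, over $\{\xi'<\xi\}$, of
$$
2\Chi-2\Chi(1-\Chi')\quad(\lambda<n)\,,\qquad
(\Chi-\Chi')-2\Chi(1-\Chi')\quad(\lambda>n)\,.
$$
Integrate first with $\xi'/\xi$ and $t$ held fixed, so that $k$ is constant. In both cases the first term contributes a multiple of $\int_A2\xi\,d\xi d\sigma$, and hence
$$
(p\omega_n)^{-2}\E(A)=K\int_A2\xi\,d\xi d\sigma-bX(A)
$$
with $K$ independent of $A$. Taking $A=B$ and using Eq.~\eqref{eq:ball} gives $K=b/(2-p)$. Insert this into Eq.~\eqref{eq:D}, and use $\int_A2\xi^{p-1}d\xi d\sigma=2v(A)/p$.
\end{proof}

\begin{lemma}\label{lem:cut}
If $U$ is a ball and $v(A\cap U)>0$, then
$$
D(A\cup U)+D(A\cap U)\le D(A)+2\,v(A\cap U)^{\frac2p-2}\,v(A\setminus U)\,v(U\setminus A)\,.
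$$
\end{lemma}

\begin{proof}
Since the kernel is positive, $\E(A\cup U)+\E(A\cap U)\ge\E(A)+\E(U)$. The volume terms in Eq.~\eqref{eq:D} form a second difference of $j$, which is bounded by means of Eq.~\eqref{eq:wj}. Finally, $D(U)=0$.
\end{proof}

Next we collect the properties of the potential that will be needed.

\begin{lemma}\label{lem:potential}
Let $\Theta=(\phi-1)/(2-p)$ on $B$, and put $Z=[\Theta(\frac14)-\Theta]_+$ and $\kappa=\int_BZ\,dv$. Then $Z=0$ for $\xi\le\frac14$, and $\Theta\ge\frac\kappa2-Z$. If $\lambda<n-1$, then
\begin{equation}\label{eq:slope}
|\phi'(\xi)|\le r\xi^{-p}\,\frac{\lambda(n-\lambda)}{2n(n-1-\lambda)}\,,\qquad\xi\ne1\,.
\end{equation}
If $n-1\le\lambda<n$, then $|\phi'(\xi)|\to\infty$ as $\xi\to1$.
\end{lemma}

\begin{proof}
The gradient of $\Phi$ is $-\int_{\partial B}|x-y|^{-\lambda}y\,dS(y)$. In our coordinates,
$$
g(\xi):=-\frac{\xi^p\phi'(\xi)}{2-p}
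=\frac r{pb}\int_{t>0}t\,\Bigl[\bigl(r+\tfrac1r-2t\bigr)^{-\frac\lambda2}-\bigl(r+\tfrac1r+2t\bigr)^{-\frac\lambda2}\Bigr]\,d\sigma\,.
$$
By convexity, the bracket is a positive decreasing function of $r+1/r$. As $r\to1$, the integral increases to $\int td^{-\lambda}d\sigma$. This limit is given by Eq.~\eqref{eq:moments} if $\lambda<n-1$, and is infinite otherwise. The last two claims follow.

On $(0,1)$, the function $g=-\xi^p\Theta'$ is positive and increasing. Thus $\Theta$ decreases, and
$$
\kappa=\int_{1/4}^1(\xi^{-p}-1)\,g\,d\xi\ge\bigl(\log4-\tfrac34\bigr)g(\tfrac14)\ge2\int_0^{1/4}g\,d\xi\,.
$$
Since $\Theta$ has mean zero, $\Theta(\frac14)=\kappa-\int_0^{1/4}g\,d\xi\ge\kappa/2$.
\end{proof}

The following lemma is the source of the factor $p-1$. Its chaining step resembles the subadditivity argument of Kindler and O'Donnell~\cite{KO}.

\begin{lemma}\label{lem:shell}
There is an absolute constant $\gamma\in(0,\frac1{10})$ with the following property. If $U_{1-\gamma}\subset A\subset U_{1+\gamma}$ and $\int_A\theta\,d\xi d\sigma=0$, then
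$$
D(A)\ge(p-1)\Bigl(\frac W{48}-(v(A)-1)^2\Bigr)\,,\quad\text{where }\ W=\int_{A\sd B}2|\xi-1|\,d\xi d\sigma\,.
$$
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\gamma$. Let $u(\theta)=\int(\Chi_A-\Chi_B)\,d\xi$, and expand $u=\sum u_\ell$ in spherical harmonics in $L^2(\sigma)$. The term $u_0$ is a constant, and $u_1=0$ by assumption.

\smallskip\noindent{\em Step 1: Pairs of rays.}
Let $(\theta,\theta')$ be a uniformly random pair of unit vectors at angle $\psi$. For $z>0$ define
$$
Q(z,\psi)=\mathbb E\int_0^\infty\Chi_A(\xi+z,\theta)\bigl(1-\Chi_A(\xi,\theta')\bigr)\,d\xi\,.
$$
Only $1-\gamma\le\xi<\xi+z\le1+\gamma$ contributes, so $Q=0$ for $z\ge2\gamma$. Put $J=(1-\gamma,1+\gamma)$. Symmetrizing in $\theta$ and $\theta'$, we obtain
$$
2\int_0^\infty Q\,dz=2\,\mathbb E\int_J(\xi-1+\gamma)\Chi_A\,d\xi-\mathbb E\bigl[(\gamma+u(\theta))(\gamma+u(\theta'))\bigr]\,,
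$$
which equals $W-\mathbb E[u(\theta)u(\theta')]$. By the Funk-Hecke formula,
\begin{equation}\label{eq:Q}
2\int_0^\infty Q(z,\psi)\,dz=\bigl(W-\|u\|_2^2\bigr)+\sum_{\ell\ge2}\bigl(1-P^n_\ell(\cos\psi)\bigr)\|u_\ell\|_2^2\,.
\end{equation}
Here $P^n_\ell$ is the Gegenbauer polynomial for the sphere in $\RR^n$, normalized by $P^n_\ell(1)=1$. The case $\psi=0$ shows that $W\ge\|u\|_2^2$.

For any $M+1$ points, $\Chi_A(x_M)(1-\Chi_A(x_0))\le\sum_i\Chi_A(x_{i+1})(1-\Chi_A(x_i))$. Take their directions equally spaced along a random great circle, and their $\xi$-coordinates equally spaced as well. This gives
\begin{equation}\label{eq:chain}
Q(Mz,M\psi)\le M\,Q(z,\psi)\qquad\text{for }M\psi\le\pi\,.
\end{equation}

\smallskip\noindent{\em Step 2: Caps.}
For $\rho>0$, let $b_\rho$, $q_\rho$, and $h_\rho$ be the integrals of $1-t$, $t$, and $t(1-t^2)$ over the cap $\{d<\rho\}$. For $\rho\ge2$ we have $q_\rho=h_\rho=0$. For $\rho<2$, integrating the density of $t$ gives
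$$
0\le h_\rho=\frac{n-1}{n+1}(1-t_\rho^2)\,q_\rho\,,\qquad t_\rho=1-\frac{\rho^2}2\,.
$$
Also $h_\rho\le2b_\rho$. With $\psi=\arccos t$, we claim that
\begin{equation}\label{eq:cap}
\int_{d<\rho}2\int_0^{\sqrt\gamma\rho}Q(z,\psi)\,dz\,d\sigma\ge\Bigl(b_\rho+\frac{h_\rho}8\Bigr)(W-u_0^2)\,.
\end{equation}
We use Laplace's formula $P^m_\ell(t)=\mathbb E(t+i\sqrt{1-t^2}\,\zeta)^\ell$ for $m\ge3$, where $\zeta$ is a coordinate of a random unit vector in $\RR^{m-1}$. It implies
\begin{equation}\label{eq:Laplace}
|P^m_\ell(t)|\le\mathbb E\bigl(1-(1-t^2)(1-\zeta^2)\bigr)^{\ell/2}\,,\qquad\mathbb E(1-\zeta^2)\ge\tfrac12\,.
\end{equation}
In particular, $1-P_\ell^m(t)\ge\frac12(1-t^2)$ for $\ell\ge2$, and this clearly also holds for $\ell=1$.

If $\rho\ge2\sqrt\gamma$, then Eq.~\eqref{eq:Q} applies directly. The coefficient of $W-\|u\|_2^2$ is the measure of the cap, $b_\rho+q_\rho$. For $\rho<2$, the Gegenbauer equation gives $\int_{d<\rho}P^n_\ell\,d\sigma=q_\rho P^{n+2}_{\ell-1}(t_\rho)$. The coefficient of $\|u_\ell\|_2^2$ is therefore
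$$
b_\rho+q_\rho\bigl(1-P^{n+2}_{\ell-1}(t_\rho)\bigr)\ge b_\rho+\tfrac12h_\rho\,.
$$
For $\rho\ge2$ all coefficients equal $b_\rho=1$. This proves Eq.~\eqref{eq:cap} for $\rho\ge2\sqrt\gamma$.

If $\rho<2\sqrt\gamma$, let $M=\lceil2\sqrt\gamma/\rho\rceil$. Then $M\psi\le2\pi\sqrt\gamma$ on the cap, and Eq.~\eqref{eq:chain} gives
$$
\int_0^{\sqrt\gamma\rho}Q(z,\psi)\,dz\ge M^{-2}\int_0^\infty Q(z,M\psi)\,dz\,.
$$
For $\gamma$ small and all $\ell\ge2$, we have
$$
M^{-2}\int_{d<\rho}\bigl(1-P^n_\ell(\cos M\psi)\bigr)\,d\sigma\ge\frac58\int_{d<\rho}\psi^2\,d\sigma\ge\frac54b_\rho\,.
$$
For $n\ge3$ the first inequality holds pointwise: $1-P_2^n(\cos y)\ge\sin^2y$, and Eq.~\eqref{eq:Laplace} gives $1-P^n_\ell(\cos y)\ge\frac34\sin^2y-\sin^4y$ for $\ell\ge3$. For $n=2$ it holds because the mean of $1-\cos\ell y$ over a short interval $[0,Y]$ is $1-\frac{\sin\ell Y}{\ell Y}\ge\frac12Y^2$. The coefficient of $W-\|u\|_2^2$ is also at least $\frac54b_\rho$. Since $\frac54b_\rho\ge b_\rho+\frac18h_\rho$, Eq.~\eqref{eq:cap} follows.

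\smallskip\noindent{\em Step 3: Conclusion.}
For $\xi,\xi'\in J$ and $z=|\xi-\xi'|$, we have $r/r'+r'/r-2\le25z^2/n^2$. Hence
\begin{align*}
k&\ge\bigl(1+25\gamma n^{-2}\bigr)^{-\lambda/2}\max\{d,z/\sqrt\gamma\}^{-\lambda}\\
&\ge\bigl(1-25\gamma(p-1)\bigr)\int_0^\infty\Chi_{\{d<\rho,\ z<\sqrt\gamma\rho\}}\,\lambda\rho^{-\lambda-1}\,d\rho\,.
\end{align*}
The integrals of $b_\rho$ and $h_\rho$ against $\lambda\rho^{-\lambda-1}d\rho$ are $b$ and $b\langle t(1+t)\rangle$. By Eqs.~\eqref{eq:cap} and~\eqref{eq:moments},
$$
X(A)\ge\Bigl(1+\frac{p-1}{24}\Bigr)(W-u_0^2)-C\gamma(p-1)W\,.
$$
Let $\mu=v(A)-1$. Then $\mu=pu_0+O((p-1)W)$. Moreover $|u_0|\le\gamma$ and $u_0^2\le W\le2\gamma^2$. By Eq.~\eqref{eq:wj},
\begin{align*}
\int(\Chi_A-\Chi_B)\,w\,d\xi d\sigma&=W+O(\gamma(p-1)W)\,,\\
j(1+\mu)-j(1)&=u_0^2+O(\gamma(p-1)W)\,.
\end{align*}
Applying Lemma~\ref{lem:identity} to $A$ and to $B$ and subtracting, we obtain
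$$
D(A)\ge(p-1)\Bigl(\frac{W-u_0^2}{24}-C\gamma W\Bigr)\,.
$$
Since $u_0^2\le2\mu^2+C\gamma W$, the claim follows for $\gamma$ small.
\end{proof}

From now on $\gamma$ is fixed, and constants may depend on it. For a set $A$, define
$$
A_0=(A\cap U_{1+\gamma})\cup U_{1-\gamma}\,,\qquad S=A\setminus U_{1+\gamma}\,,\qquad H=U_{1-\gamma}\setminus A\,.
$$
Let $m=v(S)+v(H)$, let $W$ be the quantity of Lemma~\ref{lem:shell} for $A_0$, and let
$$
N=\int_{A\sd B}\min\{1,|\xi^p-1|\}\,dv\,.
$$
Then $cN\le W+m\le CN$. We call $A$ {\em centered} if $v(A)=1$, $\E(A)$ is finite, and $\int_{A_0}\theta\,d\xi d\sigma=0$. For such sets, Lemma~\ref{lem:shell} gives
\begin{equation}\label{eq:A0}
D(A_0)\ge(p-1)\Bigl(\frac W{48}-m^2\Bigr)\,.
\end{equation}

\begin{lemma}\label{lem:center}
If $v(A)=1$ and $\E(A)$ is finite, then $A$ has a centered translate for which $\beta(A)\le N\le C\beta(A)$.
\end{lemma}

\begin{proof}
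Let $F$ be the continuous radial function that is constant on $U_{1-\gamma}$, vanishes outside $U_{1+\gamma}$, and satisfies $dF/dr=-n\xi^{1-p}$ in between. The function $y\mapsto\int_AF(x-y)\,dx$ is $C^1$ and has compact support. Translate $A$ so that its maximum is at $y=0$. The condition $\int_A\nabla F=0$ says that $A$ is centered. For every translation $\tau$,
$$
\int_BF\,dv-\int_{\tau A}F\,dv=\int_{(\tau A)\sd B}\bigl|F-F|_{\partial B}\bigr|\,dv\,,
$$
and the left hand side is smallest at the identity. Since $dF/d\xi=-pr\xi^{-p}$ in the shell, the last integrand is comparable to $\min\{1,|\xi^p-1|\}$.
\end{proof}

It remains to control the mass $m$ outside the shell. We do this first for $p$ near $2$ or larger.

\begin{lemma}\label{lem:large}
There are absolute constants $p_0\in(\frac32,2)$ and $\eps_1>0$ such that $D(A)\ge cN$ whenever $p\ge p_0$, $A$ is centered, and $N\le\eps_1$.
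\end{lemma}

\begin{proof}
Let $\Lambda$ be a large number, to be chosen at the end; $c$ and $C$ do not depend on it. Since $-L(s)\ge\int_s^1y^{1-p_0}dy$ for $s<1$, we can choose $p_0$ and $v_0>0$ so that $j(v)\le-\Lambda v$ for all $p\ge p_0$ and $v\le v_0$. As $D\ge0$, Lemma~\ref{lem:identity} yields
\begin{equation}\label{eq:small}
X(G)\ge\int_Gw\,d\xi d\sigma+\Lambda v(G)\qquad\text{if }v(G)\le v_0\,.
\end{equation}
The part of $A\sd B$ where $|\xi-1|\ge\gamma/2$ has $v$-measure at most $CN$. We take $\eps_1$ so small that this is less than $v_0$ and $8^{-4}/2$. By one or two applications of Lemma~\ref{lem:cut}, we have $D(A_0)\le D(A)+Cm$, and
\begin{equation}\label{eq:cuts}
D(A')\le D(A)+CN
\end{equation}
for each of the sets $A'$ defined in the three steps below. With Eq.~\eqref{eq:A0}, the first of these bounds gives
\begin{equation}\label{eq:first}
D(A)\ge cN-Cm\,.
\end{equation}
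We will show that $\Lambda m\le C(D(A)+N)$. For $\Lambda$ large, this and Eq.~\eqref{eq:first} prove the lemma.

Two of the steps use a monotone change of variables $\xi\mapsto T(\xi)>0$, with $\theta$ fixed, such that $|T'|\le1$ and $|T'|/T\ge1/\xi$. Such a map can only increase $|\log(\xi/\xi')|$, and so it can only decrease the measure $k\,d\xi d\xi'$.

\smallskip\noindent{\em Step 1: Mass outside.}
Let $a=1+\gamma/2$, $A'=A\cup U_a$, and $G=A\setminus U_a$. Apply Lemma~\ref{lem:identity} to $A'$ and $U_a$. Since $j$ increases on $(1,\infty)$,
$$
D(A')\ge X(A')-\int_Gw\,d\xi d\sigma\,.
$$
Take $T(\xi)=\xi-a$ on $(a,\infty)$. Each pair of points counted in $X(TG)$ is the image of a pair counted in $X(A')$, so $X(A')\ge X(TG)$. Moreover, $cv(S)\le v(TG)\le v(G)$. By Eq.~\eqref{eq:small},
$$
D(A')\ge c\Lambda v(S)-\int_G\bigl(w(\xi)-w(\xi-a)\bigr)\,d\xi d\sigma\,.
$$
Since $w'=2+2(p-1)\xi^{p-2}L\le8\max\{1,\xi\}^{p-1}$, the last integral is at most $Cv(G)\le CN$. By Eq.~\eqref{eq:cuts}, $\Lambda v(S)\le C(D(A)+N)$.

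\smallskip\noindent{\em Step 2: Holes of moderate depth.}
Let $m_1=v(H\setminus U_{1/8})$. Take $a=1-\gamma/2$, $A'=(A\cap U_a)\cup U_{1/8}$, and $G=U_a\setminus A'$. Since $w\ge-2$ and $j$ decreases on $(0,1)$, Lemma~\ref{lem:identity} gives $D(A')\ge X(A')-Cv(G)$. Now take the decreasing map
$$
T(\xi)=\frac1{64}\Bigl(\frac1\xi-\frac1a\Bigr)\,,\qquad\frac18<\xi<a\,.
$$
A pair counted in $X(TG)$ is the image of a point of $G$ and a point of $A'$ farther from the origin. Hence again $X(A')\ge X(TG)$. Also $cm_1\le v(TG)\le v(G)$, and $\int_{TG}w\,d\xi d\sigma\ge-Cv(G)$. By Eqs.~\eqref{eq:small} and~\eqref{eq:cuts}, $\Lambda m_1\le C(D(A)+N)$.

\smallskip\noindent{\em Step 3: Deep holes.}
Let $m_2=v(H\cap U_{1/8})$. For $a\in[\frac12,\frac34]$, take $A'=A\cap U_a$, $G=U_a\setminus A$, and $\mu=v(G)\ge m_2$. For both signs of $n-\lambda$,
$$
\E(A')=\E(U_a)-2a^{2-p}\,\E(B)\int_G\phi(\xi/a)\,dv+\E(G)\,.
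$$
Insert this into Eq.~\eqref{eq:D}, and use $\E(G)\le\E(G^*)$, to obtain
\begin{align*}
D(A')&\ge j(a^p-\mu)-j(a^p)-j(\mu)+2\mu\Bigl(L(a)-\frac1p\Bigr)+2a^{2-p}\!\int_G\Theta(\xi/a)\,dv\\
&\ge(\Lambda-C+c\kappa)\,\mu-C\int_GZ(\xi/a)\,dv\,.
\end{align*}
The second line uses Lemma~\ref{lem:potential}. We now integrate over $a$. The function $\xi\mapsto\int_{1/2}^{3/4}Z(\xi/a)\Chi_{\{\xi<a\}}\,da$ vanishes outside $[\frac18,\frac34]$, and is bounded by $C\int_{1/4}^1Z(s)\,ds\le C\kappa$. For $\Lambda$ large it follows that
$$
(\Lambda+\kappa)\,m_2\le C\bigl(D(A)+N+\kappa m_1\bigr)\,.
$$
By Step 2, $\Lambda m_2\le C(D(A)+N)$. Since $m=v(S)+m_1+m_2$, the proof is complete.
\end{proof}

The loss $Cm$ in Eq.~\eqref{eq:first} is too large when $p$ is near $1$. For $p\le p_0$ we use positive definiteness instead. Constants may now depend on $p_0$.

\begin{lemma}\label{lem:smallp}
There is an absolute constant $\eps_2>0$ such that $\delta(A)\ge c(p-1)N$ whenever $p\le p_0$, $\lambda\le n-\frac32$, $A$ is centered, and $N\le\eps_2$.
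\end{lemma}

\begin{proof}
Put $V_0=V(A_0\sd B)$ and $V_1=V(S)+V(H)$. The assumptions imply $n-1-\lambda\ge\frac13(n-\lambda)$, so Eq.~\eqref{eq:slope} gives
\begin{equation}\label{eq:V0}
V_0\le C(p-1)W\,.
\end{equation}
We also need the lower bound
\begin{equation}\label{eq:V1}
V(G)\ge c(p-1)\,v(G)\qquad\text{for }G=S\text{ and }G=H\,.
\end{equation}
To see it, remove from $B$ a thin annulus of $v$-measure $\mu$ just outside $U_{1-\gamma}$, and add one of the same measure just outside $B$. The resulting set has deficit at least $c(p-1)\mu$ by Lemma~\ref{lem:shell}, and at most $2\mu(\phi(1-\gamma)-\phi(1)+o(1))$ as $\mu\to0$ by Eq.~\eqref{eq:V}. Thus $\phi(1-\gamma)-\phi(1)\ge c(p-1)$. In the same way $\phi(1)-\phi(1+\gamma)\ge c(p-1)$, and Eq.~\eqref{eq:V1} follows because $\phi$ is decreasing.

For any set $G$, let $f_G=\Chi_G-v(G)\Chi_B$. Then $f_A=f_{A_0}+f_S-f_H$. Writing $v=v(A_0)$, we find from Eqs.~\eqref{eq:D} and~\eqref{eq:inner} that
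$$
\|f_{A_0}\|_\E^2=vV_0-(2-p)D(A_0)+\Bigl[v^{2/p}+v^2-2v-\tfrac2pv(v-1)\Bigr]\,.
$$
The bracket and its derivative vanish at $v=1$. Its second derivative, $2(\frac2p-1)(\frac1pv^{2/p-2}-1)$, is negative for $v\ge e^{-1/2}$. Hence for $\eps_2$ small,
$$
\|f_{A_0}\|_\E^2\le(1+m)V_0-(2-p)D(A_0)\,.
$$
Now let $G$ be $S$ or $H$, and put $\mu=v(G)$ and $\nu=2(p-1)/p$. We have $\|\Chi_G\|_\E^2\le\mu^{2/p}$ by the Riesz-Sobolev inequality, and $\int_G\phi\,dv\ge\frac\mu p-\frac12V(G)$. Therefore
$$
\|f_G\|_\E^2\le\mu^2(\mu^{-\nu}-1+\nu)+\mu V(G)\le\nu\mu^{2/p}\Bigl(1+\log\frac1\mu\Bigr)+\mu V(G)\,.
$$
By Eq.~\eqref{eq:V1}, this is at most $C\mu^{2/p_0-1}(1+\log\frac1\mu)V(G)$.

Fix $\eta\in(0,1)$. If $\eps_2$ is small enough in terms of $\eta$, then
\begin{align*}
\|f_A\|_\E^2&\le(1+\eta)\|f_{A_0}\|_\E^2+\frac4\eta\bigl(\|f_S\|_\E^2+\|f_H\|_\E^2\bigr)\\
&\le(1+3\eta)V_0-(2-p)D(A_0)+\tfrac12V_1\,.
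\end{align*}
By Eq.~\eqref{eq:V}, $\delta(A)=V_0+V_1-\|f_A\|_\E^2$. Using Eqs.~\eqref{eq:A0}, \eqref{eq:V0}, and~\eqref{eq:V1}, we conclude that
$$
\delta(A)\ge(p-1)\bigl(cW-C\eta W+cm-Cm^2\bigr)\,.
$$
Choose first $\eta$ and then $\eps_2$ small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:strong}]
We may assume that $\E(A)$ is finite. We may also assume that $A$ is bounded, by intersecting it with a large ball $U$. Indeed, volume and $\beta$ are continuous in $L^1$, and $\E(A\cap U)\to\E(A)$ for $\lambda<n$. For $\lambda>n$, the first inequality in the proof of Lemma~\ref{lem:cut}, together with $\E(A\cup U)\le\E((A\cup U)^*)\le\E(U)$, gives $\E(A\cap U)\ge\E(A)$. By scaling, let $v(A)=1$.

Suppose first that $p\ge p_0$ or $\lambda\le n-\frac32$. By Lemmas~\ref{lem:center}, \ref{lem:large}, and~\ref{lem:smallp}, there is an absolute constant $\eps>0$ such that
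\begin{equation}\label{eq:goal}
D(A)\ge c(p-1)\beta(A)
\end{equation}
whenever $\beta(A)\le\eps$. To remove this restriction, recall that the polarization of $A$ in a half-space $\Pi$, with reflection $s$ at $\partial\Pi$, is
$$
A^\Pi=\bigl((A\cup sA)\cap\Pi\bigr)\cup\bigl((A\cap sA)\setminus\Pi\bigr)\,.
$$
Polarization preserves volume and does not decrease $\E$, and a suitable sequence of iterated polarizations of $A$ converges to $A^*$ in $L^1$; see~\cite{BS,VS}. As $\Pi$ is translated, $A^\Pi$ moves continuously in $L^1$, and it equals $A$ once $\Pi\supset A$. Thus $A$ can be joined to sets arbitrarily close to $B$ by a continuous path of bounded sets of the same volume, on which $D\le D(A)$. If $\beta(A)>\eps$, the path contains a set $A'$ with $\beta(A')=\eps$, and
$$
D(A)\ge D(A')\ge c(p-1)\eps\ge\tfrac12c\,\eps\,(p-1)\beta(A)\,.
$$

In the remaining case, $p<p_0$ and $\lambda>\lambda':=n-\frac32$. Since $n-\lambda\ge n(2-p_0)/2$, we have $n\le C$ and $n-\lambda\ge c$. Hence the energies of $B$ for the exponents $\lambda$ and $\lambda'$ lie between $c$ and $C$. The function
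$$
\Gamma(\rho)=\iint_{|x-y|<\rho}\bigl(\Chi_B(x)\Chi_B(y)-\Chi_A(x)\Chi_A(y)\bigr)\,dxdy
$$
is nonnegative by the Riesz-Sobolev inequality, and is nonincreasing for $\rho\ge2$. Therefore
$$
\int_0^\infty\Gamma\,\lambda'\rho^{-\lambda'-1}\,d\rho\le C\int_0^3\Gamma\,\rho^{-\lambda'-1}\,d\rho\le C\int_0^\infty\Gamma\,\lambda\rho^{-\lambda-1}\,d\rho\,.
$$
The outer integrals are the values of $\E(B)-\E(A)$ for $\lambda'$ and $\lambda$. So Eq.~\eqref{eq:goal} for $\lambda'$, which we have proved, implies it for $\lambda$.

For optimality, let $u=\theta_1\theta_2$ and $A_\eps=\{\xi<1+\eps u(\theta)\}$, so that $v(A_\eps)=1+O(\eps^2)$ as $\eps\to0$. Since $k\le d^{-\lambda}$ and $1-P_2^n=\frac n{n-1}(1-t^2)$,
$$
X(A_\eps)\le\frac{\eps^2}{2b}\iint\frac{(u(\theta)-u(\theta'))^2}{d^{\lambda}}\,d\sigma d\sigma'
=\frac n{n-1}\langle1+t\rangle\,\eps^2\|u\|_2^2=p\,\eps^2\|u\|_2^2\,.
$$
By Lemma~\ref{lem:identity} and Eq.~\eqref{eq:wj}, $D(A_\eps)\le(p-1)\eps^2\|u\|_2^2+O(\eps^3)$. If a set $A$ is symmetric about the origin, then for every $y$,
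$$
v\bigl(A^*\sd(A^*+y)\bigr)\le v\bigl((A^*-y)\sd(A^*+y)\bigr)\le2v\bigl(A\sd(A^*+y)\bigr)\,,
$$
and hence $\alpha(A)\ge v(A\sd A^*)/(6v(A))$. The moments of $\sigma$ satisfy $\|u\|_4^4\le9\|u\|_2^4$, so $\|u\|_1\ge\frac13\|u\|_2$ by H\"older's inequality. This gives $\alpha(A_\eps)\ge\frac1{18}p\eps\|u\|_2+O(\eps^2)$, and
\begin{equation}\label{eq:example}
\limsup_{\eps\to0}\frac{\delta(A_\eps)}{\alpha(A_\eps)^2}\le324\,\frac{|2-p|(p-1)}{p^2}=162\,\frac{\lambda|n-\lambda|}{n^2}\,.
\end{equation}
This completes the proof of both theorems.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
For $\lambda>n$,
$$
-\E(A)=\frac12\int|z|^{-\lambda}\,\Vol\bigl(A\sd(A+z)\bigr)\,dz\,.
$$
The volume in the integrand is at most $2\Vol(A)$. It is also at most $\int_{\partial^*A}|z\cdot\mathbf n|$, where $\mathbf n$ is the normal on the reduced boundary, and for a ball this bound is asymptotically exact as $z\to0$. It follows that
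$$
\limsup_{\lambda\uparrow n+1}\,(n+1-\lambda)|\E(A)|\le\omega_{n-1}\Per(A)\,,
$$
and that for $A^*$ the limit exists and equality holds. Now let $\lambda\uparrow n+1$ in Theorem~\ref{thm:strong}.

For optimality, take $\{|x|<1+\eps u(\theta)\}$ with $u=\theta_1\theta_2$. Its isoperimetric deficit is $\frac{n+1}2\eps^2\|u\|_2^2+O(\eps^3)$, by the second variation of the perimeter. As above, its asymmetry is at least $\frac n{18}\eps\|u\|_2+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Guo}]
Let $v(A)=1$, with $A$ in any position. Put $G=\{|x|^n<\frac12\}\setminus A$, $A'=A\cup G$, and $\mu=v(G)$, so that $\mu\le\min\{1,2N\}$. By the Riesz-Sobolev inequality and Eq.~\eqref{eq:inner}, we have $\|\Chi_G\|_\E^2\le\mu$ and
$$
\|\Chi_{A'}-\Chi_B\|_\E^2\le(1+\mu)^{2/p}-1-\frac{2\mu}p+V(A'\sd B)\le\mu^2+V(A'\sd B)\,.
$$
To bound the last term, use Eq.~\eqref{eq:slope} where $\frac12\le|x|^n\le2$, and $|\phi-\frac1p|\le1$ where $|x|^n>2$. This gives
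$$
\|\Chi_A-\Chi_B\|_\E^2\le C\,\frac{n-\lambda}{n-1-\lambda}\,N\,.
$$
Minimize over translations and apply Theorem~\ref{thm:strong}.

For the other claims, consider the sets $A_\eps$, rescaled to $v=1$. By Eq.~\eqref{eq:V},
$$
\inf_\tau\|\Chi_{\tau A_\eps}-\Chi_B\|_\E^2=\inf_\tau V\bigl((\tau A_\eps)\sd B\bigr)-\delta(A_\eps)\,.
$$
For $\lambda=n-2$, the explicit Newton potential of the ball shows that $|\phi-\frac1p|\ge c\min\{1,|\xi^p-1|\}$. The infimum on the right is then at least $c\,\alpha(A_\eps)^2$, while $\delta(A_\eps)\le C\alpha(A_\eps)^2/n$ by Eq.~\eqref{eq:example}. So the best constant is $O(1/n)$.

For $n-1\le\lambda<n$, the infimum is at least the value of $V$ on two annuli adjacent to $\partial B$, each of $v$-measure $\alpha(A_\eps)$. By the last statement of Lemma~\ref{lem:potential}, the ratio of this value to $\alpha(A_\eps)^2$ tends to infinity as $\eps\to0$. Since $\delta(A_\eps)=O(\alpha(A_\eps)^2)$, no positive constant is possible.
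\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AL} F.~J. Almgren and E.~H. Lieb,
Symmetric decreasing rearrangement is sometimes continuous,
{\em J. Amer. Math. Soc.} 2 (1989), 683--773.

\bibitem{BS} F. Brock and A.~Yu. Solynin,
An approach to symmetrization via polarization,
{\em Trans. Amer. Math. Soc.} 352 (2000), 1759--1796.

\bibitem{BC} A. Burchard and G.~R. Chambers,
Geometric stability of the Coulomb energy,
{\em Calc. Var. Partial Differential Equations} 54 (2015), 3241--3250.

\bibitem{BC2} A. Burchard and G.~R. Chambers,
A stability result for Riesz potentials in higher dimensions,
arXiv:2007.11664.

\bibitem{CLT} L. Chen, G. Lu, and H. Tang,
Optimal stability of Hardy-Littlewood-Sobolev and Sobolev inequalities of arbitrary orders with dimension-dependent constants,
preprint (2024).

\bibitem{Christ} M. Christ,
A sharpened Riesz-Sobolev inequality,
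arXiv:1706.02007.

\bibitem{DEFFL} J. Dolbeault, M.~J. Esteban, A. Figalli, R.~L. Frank, and M. Loss,
Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence,
{\em Camb. J. Math.} 13 (2025); arXiv:2209.08651.

\bibitem{FFMMM} A. Figalli, N. Fusco, F. Maggi, V. Millot, and M. Morini,
Isoperimetry and stability properties of balls with respect to nonlocal energies,
{\em Comm. Math. Phys.} 336 (2015), 441--507.

\bibitem{FiMP} A. Figalli, F. Maggi, and A. Pratelli,
A mass transportation approach to quantitative isoperimetric inequalities,
{\em Invent. Math.} 182 (2010), 167--211.

\bibitem{FL} R.~L. Frank and E.~H. Lieb,
Proof of spherical flocking based on quantitative rearrangement inequalities,
{\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021); arXiv:1909.04595.

\bibitem{Fu} B. Fuglede,
Stability in the isoperimetric problem for convex or nearly spherical domains in $\RR^n$,
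{\em Trans. Amer. Math. Soc.} 314 (1989), 619--638.

\bibitem{FJ} N. Fusco and V. Julin,
A strong form of the quantitative isoperimetric inequality,
{\em Calc. Var. Partial Differential Equations} 50 (2014); arXiv:1111.4866.

\bibitem{FMP} N. Fusco, F. Maggi, and A. Pratelli,
The sharp quantitative isoperimetric inequality,
{\em Ann. of Math.} 168 (2008), 941--980.

\bibitem{FP} N. Fusco and A. Pratelli,
Sharp stability for the Riesz potential,
{\em ESAIM Control Optim. Calc. Var.} 26 (2020); arXiv:1909.11441.

\bibitem{KO} G. Kindler and R. O'Donnell,
Gaussian noise sensitivity and Fourier tails,
{\em Proc. 27th IEEE Conference on Computational Complexity} (2012), 137--147.

\bibitem{VS} J. Van Schaftingen,
Universal approximation of symmetrizations by polarizations,
{\em Proc. Amer. Math. Soc.} 134 (2006), 177--186.

\bibitem{YY} X. Yan and Y. Yao,
Sharp stability for the interaction energy,
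{\em Arch. Ration. Mech. Anal.} 246 (2022); arXiv:2008.07502.

\bibitem{ZZ} Y. Zhou and W. Zou,
Gradient stability for the Sobolev inequality with optimal dimensional dependence,
arXiv:2611.16946.

\end{thebibliography}

\end{document}
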